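\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\def\QED{\hfill$\blacksquare$\par\vskip 4pt}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\d{{\mathrm d}}
\def\Re{\mathrm{Re}\,}
\def\Im{\mathrm{Im}\,}
\def\e{{\mathbf e}}

\begin{document}

\begin{center}
{\huge WKB asymptotics of the Jost function and\\[4pt] Weyl law for static black holes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small 2020 Mathematics Subject Classification. Primary 35B34, Secondary 34M60, 30F30, 83C57}

\begin{abstract}
We count the quasinormal frequencies of the wave equation on spherically symmetric black holes of dimension $d+1$. The growth rate of the Jost function at large frequency and angular momentum is expressed via periods of a rational quadratic differential. We deduce that the number of frequencies of modulus at most $R$ is asymptotic to $CR^d$, $C>0$, for the four-dimensional Schwarzschild black hole and for non-degenerate Schwarzschild--de Sitter and Schwarzschild--anti-de Sitter black holes of any dimension. For these spacetimes this proves the power law conjectured by Jaramillo, Macedo, Meneses-Rojas, Raffaelli and Al Sheikh \cite{JMMRA}.
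\end{abstract}

\tableofcontents

\section{Introduction}

This paper is devoted to the distribution of quasinormal frequencies of the wave equation on a static black hole of dimension $d+1\geq 4$. The metric has the form
\begin{equation}
-f\,\d t^2+\frac{\d r^2}{f}+r^2g_{S^{d-1}}\;,\qquad
f(r)=1-\frac{2M}{r^{d-2}}+\frac{q^2}{r^2}-\Lambda r^2\;.
\end{equation}
Here $M>0$, the number $\Lambda\in\R$ is the rescaled cosmological constant, and the real charge $q$ is zero unless $d=3$. We assume that all complex zeros of $f$ are simple and that $f>0$ on an interval $(r_-,r_+)$ (the exterior), where $r_->0$ is a zero of $f$. For $\Lambda>0$ the point $r_+$ is also a zero of $f$; for $\Lambda\leq0$ we have $r_+=\infty$. The finite ends of the exterior are called {\it horizons}. We put
$$
\kappa_\pm=\frac12|f'(r_\pm)|\;,\qquad \sigma=\sum_{\rm horizons}\frac1{\kappa_\pm}\;,\qquad r_*=\int_{r_0}^r\frac{\d r}{f}\;,
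$$
where $r_0$ is a fixed point of the exterior.

Spherical harmonics of degree $\ell$ have eigenvalue $\lambda_\ell^2=\ell(\ell+d-2)$ and form a space of dimension $D_\ell\sim 2\ell^{d-2}/(d-2)!$. The product of such a harmonic with $e^{-i\omega t}y(r)$ solves the wave equation if
\begin{equation}
(py')'=p\,\frac{\lambda^2V-\omega^2}{f^2}\,y\;,\qquad p=r^{d-1}f\;,\qquad V=\frac f{r^2}\;,
\label{rad}
\end{equation}
with $\lambda=\lambda_\ell$. The {\it outgoing} solutions $y_\pm$ of (\ref{rad}) are defined as follows.
\begin{itemize}
\item At a horizon $y_\pm$ is the Frobenius solution
\begin{equation}
y_\pm=\frac{|r-r_\pm|^{s_\pm/2}}{\Gamma(1+s_\pm)}\big(1+O(r-r_\pm)\big)\;,\qquad s_\pm=-\frac{i\omega}{\kappa_\pm}\;.
\label{frob}
\end{equation}
The Gamma factor makes it an entire function of $\omega$.
\item For $\Lambda<0$ we impose the Dirichlet condition: $y_+=r^{-d}(1+O(r^{-1}))$.
\item For $\Lambda=0$ we require $y_+\sim r^{(1-d)/2}e^{i\omega r_*}$ as $r\to\infty$ along the rays with $0<\arg(\omega r)<\pi$. The solution is brought to the real axis along a large circle. It is holomorphic in $\omega$ on the Riemann surface of the logarithm.
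\end{itemize}
Let $\Omega=\C$ if $\Lambda\neq0$, and let $\Omega$ be the Riemann surface of the logarithm if $\Lambda=0$.

\begin{definition}
The Jost function is the Wronskian $W(\omega,\lambda)=p\,(y_-'y_+-y_-y_+')$, $\omega\in\Omega$. Quasinormal frequencies are the zeros of $W(\cdot,\lambda_\ell)$, $\ell\geq0$; a zero of order $k$ is counted $kD_\ell$ times.
\end{definition}

These are the frequencies of modes which are smooth across the future horizons, as in \cite{Vasy,War}. Away from the points $-i\kappa_\pm n$, $n=1,2,\dots$, they are the poles of the continued resolvent (see Remark \ref{conv}).

We are going to study $W$ in the limit $\lambda\to+\infty$ with $\zeta=\omega/\lambda$ fixed. This limit is governed by the rational quadratic differential
\begin{equation}
Q=\frac{V(r)-\zeta^2}{f(r)^2}\,(\d r)^2
\label{Q}
\end{equation}
and by its canonical cover $v^2=Q$. For almost all $\zeta$ the vertical trajectories ($\Re v=0$) define a ribbon graph $\Sigma$ on the Riemann sphere. The zeros of $Q$ are among its vertices, and each zero of $f$ lies in a face of its own. Our first result expresses the size of $W$ as a length on this graph.

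\begin{theorem} (Th.\ref{thh}, Cor.\ref{cormu})
For almost every $\zeta\in\Omega$ the limit
\begin{equation}
h(\zeta)=\lim_{\lambda\to+\infty}\Big(\frac1\lambda\log|W(\lambda\zeta,\lambda)|+\sigma\,\Im\zeta\,\log\lambda\Big)
\label{defh}
\end{equation}
exists and is given by
\begin{equation}
h(\zeta)=\Re z_-(m_-)+\int_\gamma|\Re v|+\Re z_+(m_+)\;.
\label{hform}
\end{equation}
Here $\gamma$ is a reduced path on $\Sigma$ which represents the exterior, $m_\pm$ are its endpoints and $z_\pm$ are normalized primitives of $v$ (see Sec.\ref{graph}). The function $h$ coincides almost everywhere with a subharmonic function, and
\begin{equation}
\mu_\lambda:=\frac1\lambda\sum_{W(\omega,\lambda)=0}\delta_{\omega/\lambda}\;\longrightarrow\;\mu:=\frac1{2\pi}\Delta h
\label{mu}
\end{equation}
weakly on $\Omega$.
\end{theorem}

For $\Lambda\neq0$ let $N(R)$ be the number of quasinormal frequencies with $|\omega|\leq R$. For any $\Lambda$ let $N(R;\theta_1,\theta_2)$ be the number of those with $1\leq|\omega|\leq R$ in the sector $\{\theta_1<\arg\omega<\theta_2\}\subset\Omega$. Our main result is the following Weyl law (Th.\ref{main}).

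\begin{theorem}\label{mainint}
Let $R\to\infty$.
\begin{itemize}
\item[(a)] If $\Lambda\neq0$ then
$$
N(R)=CR^d+o(R^d)\;,\qquad C=\frac{2}{d\,(d-2)!}\int_\C\frac{\d\mu(\zeta)}{|\zeta|^d}\in(0,\infty)\;.
$$
\item[(b)] For any $\Lambda$ and all $\theta_1<\theta_2$ outside of a countable set,
\begin{equation}
N(R;\theta_1,\theta_2)=\frac{2R^d}{d\,(d-2)!}\int_{\theta_1<\arg\zeta<\theta_2}\frac{\d\mu(\zeta)}{|\zeta|^d}+o(R^d)\;.
\label{weyl}
\end{equation}
The integral is finite. It is positive if $\Lambda=0$ and $\theta_1<0<\theta_2$.
\item[(c)] For the Schwarzschild black hole ($d=3$, $\Lambda=q=0$) the formula (\ref{weyl}) holds with $\theta_1=-\pi/2$, $\theta_2=3\pi/2$, i.e. in the whole plane cut along the negative imaginary axis.
\end{itemize}
\end{theorem}

The law $N(R)\sim CR^d$ was conjectured in \cite{JMMRA} on heuristic and numerical grounds. That paper also proposes an estimate of $C$ in terms of the surface gravity and the trapped set, which we do not discuss. Its conjecture includes rotating black holes, and these are not covered here.

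The strongest earlier results known to us concern $d=3$ and give only the order of growth. J\'ez\'equel \cite{Jez} proved the upper bound $O(R^3)$ for Schwarzschild--de Sitter. Hitrik and Zworski \cite{HZ} proved the lower bound $cR^3$ for Schwarzschild and Schwarzschild--de Sitter by describing the frequencies in a small angle around the real axis; for strips this had been done in \cite{SZ,Dya}. Theorem \ref{mainint} requires control of the whole lower half-plane, where the complex turning points and the singularity $r=0$ come into play. Resonance asymptotics in discs are known in the simpler cases of radial potentials and balls \cite{Zwo,Ste}.

The method comes from the work of Bertola and Korotkin \cite{BK} (see also \cite{GMN,All}). There the monodromy of a second order equation is assembled on the graph of a quadratic differential from constant matrices at the zeros and from diagonal matrices on the edges; the logarithms of the diagonal entries (the shear coordinates) are asymptotic to periods of $v$. We apply this description to the graph of $-Q$ instead of $Q$. Then every edge matrix has rank one to leading order, and a product along a reduced path has a single dominant term. For closed surfaces the link between growth of monodromy and lengths measured by a foliation was established by Dumas \cite{Dum}. The use of the monodromy at a horizon to single out $y_\pm$, and of a Bessel model at $r=0$, goes back to Motl and Neitzke \cite{MN}, who considered fixed $\ell$. Quantization conditions in terms of periods of (\ref{Q}) appear in the physics literature, see \cite{FL,AGH}.

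Some questions left open are collected in Sec.\ref{open}.

\section{Quadratic differential of a static black hole}

\subsection{Critical points and Liouville form of the equation}

Let $S$ be the finite set of $\zeta\in\C$ such that $\zeta^2$ is zero or a critical value of the map $V:{\mathbb P}^1\to{\mathbb P}^1$ (notice that $V(\infty)=-\Lambda$ is a critical value). For $\zeta\notin S$ the differential $Q$ has double poles at the zeros of $f$ and simple zeros at the {\it turning points}, where $V=\zeta^2$. For $\Lambda=0$ it also has a pole of order four at $\infty$. Below the word ``pole" always means a pole of order at least two.

By {\it vertices} we mean the turning points, the point $0$ and, if $\Lambda\neq0$, the point $\infty$.

In terms of $z=\int v$ and $w=P^{1/2}y$, where $P=r^{d-1}\sqrt{V-\zeta^2}$, the equation (\ref{rad}) with $\omega=\lambda\zeta$ becomes
\begin{equation}
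w_{zz}=(\lambda^2+\psi)\,w\;,\qquad \psi=P^{-1/2}\,\partial_z^2P^{1/2}\;.
\label{liou}
\end{equation}
The function $\psi$ does not depend on $\lambda$. Let $Q$ have order $k$ at a vertex, and let $z$ vanish there. Then $P^{1/2}$ is the product of $z^{1/2-\nu}$ and a non-vanishing holomorphic function of $z^{2/(k+2)}$, so that
\begin{equation}
z^2\psi\to\nu^2-\tfrac14\qquad{\rm as}\quad z\to0\;.
\label{psi}
\end{equation}
The numbers $k$ and $\nu$ are as follows:
\begin{center}
\begin{tabular}{c|cccc}
vertex & turning point & $0$, if $q=0$ & $0$, if $q\neq0$ & $\infty$\\ \hline
$k+2$ & $3$ & $d-2$ & $2$ & $2$\\
$\nu$ & $1/3$ & $0$ & $1/2$ & $d/2$
\end{tabular}
\end{center}

\begin{lemma}\label{triv}
At each vertex either $\nu\in\Z$, or $\nu$ has denominator $k+2$ and the monodromy of (\ref{rad}) around the vertex is trivial.
\end{lemma}
{\it Proof.} Turning points, and the point $0$ for $q\neq0$, are ordinary points of (\ref{rad}). It remains to consider $\infty$ for odd $d$. In the variable $x=1/r$ the equation reads
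\begin{equation}
x^{d-1}\big(x^{1-d}Vy_x\big)_x=\big(\lambda^2-\omega^2/V\big)y\;,\qquad V=-\Lambda+x^2-2Mx^d+q^2x^4\;.
\label{inf}
\end{equation}
The exponents at $x=0$ are $0$ and $d$. The obstruction to a power series solution with $y(0)=1$ arises in the coefficient of $x^{d-2}$ in (\ref{inf}). Since $V$ is even modulo $x^d$, the series for $y$ is even modulo $x^d$, and this coefficient of an odd power vanishes. Thus both solutions are single-valued. \QED

\subsection{Periods. Generic frequencies}

\begin{definition}
A point $\zeta\in\Omega$ is generic if $\zeta\notin S$, $\Re\zeta\neq0$ and no vertical trajectory of $Q$ joins two (possibly equal) vertices.
\end{definition}

The differentials (\ref{Q}) form only a one-parameter family, so the following statement needs a proof.

\begin{proposition}\label{gener}
Almost every $\zeta$ is generic.
\end{proposition}
{\it Proof.} The integrals of $v$ between vertices form countably many multivalued holomorphic functions $Z(\zeta)$ on $\C\setminus S$. A vertical trajectory between vertices gives $Z\in i\R\setminus\{0\}$. For non-constant $Z$ this happens on a set of measure zero. Hence it suffices to show that a constant $Z$ equals zero.

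Continue $Z$ analytically to a ray $\zeta\to\infty$. The only point where $V=\infty$ is $r=0$, so the turning points approach $0$ along distinct limiting directions. Fix simple paths issuing from $0$ and otherwise disjoint: a loop around each zero of $f$ and, if $\Lambda\neq0$, a path to $\infty$. Near $0$ we take them straight, with directions different from the limiting ones. Together with the segments from $0$ to the turning points they form a graph. This graph contains all vertices, and its faces are discs with at most one pole each. Therefore $Z$ is a fixed integer combination of the integrals of $v$ over these paths and segments.

The density $\rho=|V|^{1/2}|\d r/f|=|r|^{-1}|f|^{-1/2}|\d r|$ is integrable at $0$, and also at $\infty$ if $\Lambda\neq0$. On the segments $|V|\geq|\zeta|^2/2$, so $|v|\leq2\rho$ and their contributions tend to zero. On each fixed path the set where $|V|\leq|\zeta|^2/2$ is connected for large $\zeta$, and there $|\sqrt{V-\zeta^2}\mp i\zeta|\leq|V/\zeta|$ for one choice of the sign. With this choice $|v\mp i\zeta\,\d r/f|\leq4\rho$ on the whole path, and the left-hand side tends to zero pointwise. By dominated convergence $Z=A\zeta+o(1)$ with some constant $A$. If $Z$ is constant then $A=0$ and $Z=0$. \QED

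\subsection{The graph $\Sigma$ and reduced paths}\label{graph}

We use the following fact about trajectories (\cite{Str}, Ch.III; see also \cite{BS}, Sec.3). Suppose that a meromorphic quadratic differential on a compact surface has a zero and a pole of order at least two, and that it has no vertical saddle connections. Then its critical vertical trajectories tend to poles and cut the surface into finitely many strips $\{0<\Re z<l\}$ and half-planes $\{\Re z>0\}$. Half-planes occur only at poles of order $n\geq3$, and there are $n-2$ of them at such a pole.

Let $\zeta$ be generic. We cut the sphere along the vertical rays issuing from all vertices, including those where $Q$ is regular. Each boundary line of a resulting strip or half-plane then contains exactly one vertex. In each strip we join the two vertices by a straight segment. In each half-plane (there are two if $\Lambda=0$ and none otherwise) we draw the horizontal ray from the vertex. These are the edges of the graph $\Sigma$. We mark the midpoint of each edge; on an infinite edge any interior point serves as the ``midpoint".

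A vertex of order $k$ has $k+2$ half-edges, which alternate with $k+2$ vertical rays. Sliding along vertical trajectories retracts the complement of the poles onto $\Sigma$; in particular, $\Sigma$ is connected. The half-strips which end at a given double pole form a punctured disc, the {\it face} of this pole.

\begin{definition}
A corner is a path which goes from a midpoint along a half-edge towards a vertex, turns around the vertex along a small arc, and leaves along a half-edge to a midpoint. Let $j\in\Z$ be the signed number of vertical rays crossed by the arc. The corner is admissible if
\begin{equation}
\frac{\sin\pi j\nu}{\sin\pi\nu}\neq0
\label{adm}
\end{equation}
(for $\nu\in\Z$ this means $j\neq0$). A reduced path is a non-empty chain of admissible corners which never reverses its direction at a midpoint.
\end{definition}

The boundary of a face of a double pole is a closed reduced path, and all its corners have $j=\pm1$.

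We attach to each end $r_\pm$ an {\it access path} $c_\pm$ leading to a midpoint $m_\pm$, a primitive $z_\pm$ of a branch of $v$ along $c_\pm$, and a {\it distinguished direction} of the edge at $m_\pm$.
\begin{itemize}
\item If $r_\pm$ is a horizon, $c_\pm$ leaves $r_\pm$ along the exterior and runs in the face of $r_\pm$ to its boundary. We normalize $z_\pm$ at $r_\pm$ by
\begin{equation}
z_\pm=a_\pm\log|r-r_\pm|-2a_\pm(\log2a_\pm-1)+o(1)\;,\qquad a_\pm=-\frac{i\zeta}{2\kappa_\pm}\notin\R\;,
\label{zpm}
\end{equation}
with the principal branch of $\log2a_\pm$. Let $\alpha_\pm$ be the boundary loop of the face based at $m_\pm$. We orient it so that $\Re z_\pm$ increases (by $2\pi|\Im a_\pm|$) after one turn. The distinguished direction is that of $\alpha_\pm$.
\item If $\Lambda<0$, $c_+$ is a half-edge issuing from the vertex $\infty$, and $z_+=\int_\infty v$ with $\Re z_+(m_+)>0$. The distinguished direction is that of $c_+$.
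\item If $\Lambda=0$, $c_+$ comes from $\infty$ along the ray $\arg r=\pi/2-\arg\zeta$, and $z_+=i\zeta r_*+o(1)$. The far part of this ray lies in one of the two half-planes. We continue it inside this half-plane, with $\Re z_+$ increasing, to the midpoint of the infinite edge. The distinguished direction points to the vertex of this edge.
\end{itemize}

The next lemma is proved in App.\ref{app}.

\begin{lemma}\label{red}
For generic $\zeta$ there exist access paths $c_\pm$ and a reduced path $\gamma$ from $m_-$ to $m_+$ with the following properties. The Wronskian of $y_-$ and $y_+$ computed along $c_-\gamma c_+^{-1}$ equals $W$. The paths $\gamma$ and $\gamma^{-1}$ start in the distinguished directions at $m_-$ and $m_+$, respectively.
\end{lemma}

\section{Growth of the Jost function}

For $T\geq1$ and $\lambda\geq0$ consider the following subharmonic function on $\Omega$:
\begin{equation}
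h_{T,\lambda}(\zeta)=\frac1T\log|W(T\zeta,\lambda)|+\sigma\,\Im\zeta\,\log T\;.
\end{equation}
From now on $C$ denotes constants which may change from line to line. We shall also use the Regge--Wheeler form of (\ref{rad}): the function $u=r^{(d-1)/2}y$ satisfies
\begin{equation}
\frac{\d^2u}{\d r_*^2}=(\lambda^2V+V_0-\omega^2)u\;,\qquad V_0=\frac{(d-1)(d-3)f^2}{4r^2}+\frac{(d-1)ff'}{2r}\;.
\label{RW}
\end{equation}

\subsection{Upper bound}

\begin{proposition}\label{upper}
Let $K\subset\Omega$ be compact and $A>0$. Then $h_{T,\lambda}\leq C$ on $K$ for all $T\geq1$ and $0\leq\lambda\leq AT$.
\end{proposition}
{\it Proof.} By Gronwall's inequality, transport along a compact path avoiding the singularities multiplies the norm of $(y,y'/T)$ by at most $e^{CT}$. So it is enough to estimate each of $y_\pm$ near its own end.

Near a horizon let $x=|r-r_\pm|$, $s=s_\pm$ and $y_\pm=x^{s/2}\sum c_nx^n$. The equation (\ref{rad}) gives
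\begin{equation}
n(n+s)\,c_n=\sum_{j<n}\beta_{nj}c_j\;,\qquad|\beta_{nj}|\leq B^{n-j}(j+T^2)\;,
\label{rec}
\end{equation}
where $\beta_{nj}$ are polynomials in $\omega,\lambda$, and $B$ depends only on $K$ and $A$. Put $c_n=b_n/\Gamma(n+1+s)$. Then $b_0=1$ and
\begin{equation}
n\,b_n=\sum_{j<n}\beta_{nj}\,b_j\prod_{i=j+1}^{n-1}(i+s)\;.
\label{recb}
\end{equation}
Let $L=T+|s|\leq CT$ and $G_n=\prod_{i=1}^n(i+L)^2/i$. We have $j+T^2\leq(n+L)^2$ and $G_j\prod_{i=j+1}^{n-1}(i+L)\leq G_{n-1}$. Hence, by induction,
$$
|b_n|\leq(2B)^nG_n\leq(2B)^n(n+L)^ne^{n+L}\;.
$$
The Stirling and reflection formulas imply $|1/\Gamma(1+\xi)|\leq e^{CU}U^{-\Re\xi}$ whenever $U\geq\max(1,|\xi|)$. Taking $\xi=n+s$ and $U=n+L$ we get
$$
|c_n|\leq e^{C(n+T)}(n+L)^{-\Re s}\leq e^{C'(n+T)}\,T^{-\Re s}\;.
$$
Thus $|y_\pm|+|y_\pm'|\leq e^{CT}T^{-\Re s}$ at a fixed small $x>0$. Since $\Re s=T\,\Im\zeta/\kappa_\pm$, this is the required bound.

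For $\Lambda<0$ the substitution $y_+=x^d\sum c_nx^n$ in (\ref{inf}) leads to (\ref{rec}) with $s=d$, and the same argument gives the bound $e^{CT}$.

Let $\Lambda=0$. On the ray $\arg r=\pi/2-\arg\omega$, $|r|\geq r_1$, with $r_1$ large and fixed, $\Im(\omega r_*)$ increases and $V,V_0=O(r^{-2})$. The function $ue^{-i\omega r_*}$ satisfies the usual Volterra equation for (\ref{RW}) on this ray, with kernel bounded by $|\lambda^2V+V_0|/|\omega|$. Hence at $|r|=r_1$
$$
|u|+|u'|/T\leq C\,|e^{i\omega r_*}|\,e^{C(1+\lambda^2)/T}\leq e^{C'T}\;.
$$
\QED

\begin{remark}\rm\label{conv}
The solution (\ref{frob}) can vanish identically only if $s=-n$ is a negative integer and $b_n=0$. By (\ref{recb}) this $b_n$ is a non-zero multiple of the obstruction to solving (\ref{rec}) with $c_0=1$. So in this case all solutions are outgoing at the horizon and the monodromy around it is scalar. Only at such points can a zero of $W$ cancel in the Green function $y_-y_+/W$. This does not affect the count in sectors which avoid the negative imaginary axis, nor Theorem \ref{mainint}(c).
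\end{remark}

\subsection{Lower bound at one point}

\begin{lemma}\label{lower}
Let $T\geq1$. If $\Lambda\neq0$ then $h_{T,\lambda}(0)\geq-C$ for $\lambda\geq1$. If $\Lambda=0$ then $h_{T,\lambda}(i)\geq-C$ for $\lambda\geq0$. In all cases $W(\cdot,\lambda)\not\equiv0$.
\end{lemma}
{\it Proof.} For $\omega$ on the positive imaginary axis the coefficient on the right-hand side of (\ref{rad}) is positive. Then $y_-$ is positive and increasing, while $y_+$ is positive and decreasing. Hence $W\geq py_-'y_+>0$.

For $\Lambda\neq0$ the same holds at $\omega=0$, where $(py')'=\lambda^2r^{d-3}y$. Here $y_-\geq1$, so $py_-'(r_0)\geq\lambda^2\int_{r_-}^{r_0}r^{d-3}\d r$. Moreover, $y_+\geq1$ if $\Lambda>0$, and $-py_+'\geq d|\Lambda|$ if $\Lambda<0$. Thus $W(0,\lambda)$ is bounded below by a positive constant for $\lambda\geq1$.

For $\Lambda=0$ we have $f'>0$ in the exterior, so $\lambda^2V+V_0\geq0$. At $\omega=iT$ the solutions of (\ref{RW}) asymptotic to $e^{\pm Tr_*}$ at $\mp\infty$ therefore dominate these exponentials, together with the moduli of their derivatives. Their Wronskian is at least $2T$. In the normalization (\ref{frob}) this gives $W(iT,\lambda)\geq e^{-CT}/\Gamma(1+\sigma T)$, and it remains to apply Stirling's formula. \QED

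\section{WKB asymptotics of the Jost function}

\subsection{Transport along progressive paths}

Given a branch of $v$, we represent a solution of (\ref{liou}) by the vector
\begin{equation}
Y=\frac12\begin{pmatrix}w+w_z/\lambda\\ w-w_z/\lambda\end{pmatrix}\;,\qquad
Y_z=\lambda\begin{pmatrix}1&0\\0&-1\end{pmatrix}Y+\frac{\psi}{2\lambda}\begin{pmatrix}1&1\\-1&-1\end{pmatrix}Y\;.
\label{sys}
\end{equation}
The change $v\to-v$ interchanges the components of $Y$, up to a common factor $\pm i$. If $Y_\pm$ represent $y_\pm$ at the same point and for the same branch, then
\begin{equation}
|W|=2\lambda\,|\det(Y_-,Y_+)|\;.
\label{Wdet}
\end{equation}
We denote by $\e_1,\e_2$ the standard basis of $\C^2$ and put $E={\rm diag}(1,0)$.

A path which avoids vertices and poles and carries a branch of $v$ is called {\it progressive} if $\Re z$ does not decrease along it. An oriented edge of $\Sigma$ is always given the branch which makes it progressive. The following is a form of the classical Liouville--Green estimate \cite{Olv}.

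\begin{lemma}\label{LG}
Let $\Phi$ be the transport matrix of (\ref{sys}) along a progressive path, and let $Z=\int v$ and $I=\int|\psi v|$ be the integrals over this path. Then
$$
\big\|e^{-\lambda Z}\Phi-{\rm diag}(1,e^{-2\lambda Z})\big\|\leq e^{I/\lambda}-1\;.
$$
If the path starts at a pole, $I<\infty$, and $e^{-\lambda z}Y\to\e_1$ at the pole, then $\|e^{-\lambda z}Y-\e_1\|\leq e^{I/\lambda}-1$ along the path.
\end{lemma}
{\it Proof.} Expand $e^{-\lambda z}\Phi$ into iterated integrals of the last term of (\ref{sys}), whose matrix has norm $|\psi|/\lambda$. The free propagators ${\rm diag}(1,e^{-2\lambda(z-z')})$ have norm one. Hence the $n$-th term is bounded by $(I/\lambda)^n/n!$. The second statement follows by letting the initial point tend to the pole. \QED

\subsection{Local connection problem: the Bessel model}

In the rest of this section, except for the last subsection, $\zeta$ is generic and fixed.

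\begin{proposition}\label{corner}
The transport matrix along a reduced path satisfies
\begin{equation}
\Phi=e^{\lambda Z}\big(cE+o(1)\big)\;,\qquad\lambda\to+\infty\;,
\label{rank1}
\end{equation}
where $c\neq0$ and $Z$ is the sum of the integrals of $v$ over the oriented half-edges of the path. In particular, $\Re Z=\int|\Re v|$, the small arcs being omitted.
\end{proposition}
{\it Proof.} The branches of $v$ on consecutive corners agree at their common midpoint, and $E^2=E$. So it is sufficient to consider one admissible corner.

Let $z$ vanish at its vertex and put $t=\lambda z$. We take the small arc on the circle $|t|=1$. By (\ref{psi}) the equation (\ref{liou}) converges, locally uniformly in $t\neq0$, to
\begin{equation}
w_{tt}=\Big(1+\frac{\nu^2-1/4}{t^2}\Big)w\;.
\label{bessel}
\end{equation}

On the outgoing half-edge $\arg t$ is constant, and $|\arg t|<\pi/2$ for the progressive branch. Let $Z_{out}$ be the value of $z$ at the midpoint and $\Phi_{out}$ the transport from $|t|=1$ to the midpoint. Split this path at the point $t_1$ with $|t_1|$ large. On the second part $I\leq C\lambda/|t_1|$, so by Lemma \ref{LG} its transport matrix is $e^{\lambda Z_{out}-t_1}(E+O(1/|t_1|)+o(1))$. On the first part the transport converges to that of (\ref{bessel}). We let first $\lambda\to\infty$ and then $|t_1|\to\infty$. It follows that $e^{-\lambda Z_{out}}\Phi_{out}$ tends to the map which sends the initial data of a solution $w$ of (\ref{bessel}) to $(\lim_{t\to\infty}e^{-t}w)\,\e_1$. This map has rank one. Its kernel is spanned by the recessive solution $\sqrt t\,K_\nu(t)$.

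The same applies to the incoming half-edge traversed backwards. Transport matrices have determinant one, so their inverses are their adjugates. Passing to the adjugate interchanges the kernel and the image of a $2\times2$ matrix of rank one. Hence the normalized incoming transport tends to a map of rank one whose image is the recessive solution of the incoming half-edge. Its kernel is $\C\e_1$ for the backward branch of $v$, i.e. $\C\e_2$ for the forward one.

The transport along the arc converges to that of (\ref{bessel}). Multiplying the three limits we get (\ref{rank1}). Here $c\neq0$ if and only if the incoming recessive solution, continued along the arc, is not recessive on the outgoing half-edge. If $t$ is the variable of the outgoing half-edge, this continuation is a multiple of $\sqrt t\,K_\nu(te^{\pi ij})$. By (10.34.2) of \cite{DLMF},
$$
K_\nu(te^{\pi ij})=e^{-\pi ij\nu}K_\nu(t)-\pi i\,\frac{\sin\pi j\nu}{\sin\pi\nu}\,I_\nu(t)\;,
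$$
where for integer $\nu$ one takes the limit. Thus $c\neq0$ is equivalent to (\ref{adm}). \QED

\subsection{Outgoing solutions}

\begin{lemma}\label{ends}
Continue $y_\pm$ along $c_\pm$, and use at $m_\pm$ the branch of $v$ given by the distinguished direction. Then $Y_\pm(m_\pm)=A_\pm(\e_1+o(1))$, where the scalars $A_\pm$ satisfy
\begin{equation}
\frac1\lambda\log|A_\pm|+\frac{\Im\zeta}{\kappa_\pm}\log\lambda\;\longrightarrow\;\Re z_\pm(m_\pm)\;.
\label{Apm}
\end{equation}
For the end $r_+=\infty$ the term with $\log\lambda$ is omitted.
\end{lemma}
{\it Proof.} Consider first a horizon, and drop the index $\pm$. The Frobenius solution is an eigenvector of the transport along $\alpha$, and its eigenvalue has modulus $e^{2\pi\lambda|\Im a|}$. By Proposition \ref{corner} this transport has one exponentially large and one exponentially small eigenvalue, and the eigenline of the large one tends to $\C\e_1$. This gives the direction of $Y(m)$.

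To find its size, let $x$ be the local coordinate equal to $|r-r_\pm|$ on the exterior. Write $p_x/p=1/x+g(x)$ and $Q=F(x)(\d x/x)^2$, where $g$ and $F$ are holomorphic and $F(0)=a^2$. The function $\eta=xy_x/(\lambda y)$ satisfies the Riccati equation
$$
\lambda^{-1}x(\eta_x+g\eta)+\eta^2=F\;,\qquad\eta(0)=a\;.
$$
Its Taylor coefficients are determined by
$$
\Big(2a+\frac n\lambda\Big)\eta_n=F_n-\sum_{0<i<n}\eta_i\eta_{n-i}-\frac1\lambda(g\eta)_{n-1}\;.
$$
We have $|2a+n/\lambda|\geq2|\Im a|>0$. By the method of majorants, $\eta$ is holomorphic and bounded in a fixed disc, uniformly in $\lambda\geq1$. As $\lambda\to\infty$ it converges there to $\sqrt F$. Now
$$
y=\frac{x^{a\lambda}}{\Gamma(1+2a\lambda)}\exp\Big(\lambda\int_0^x(\eta-a)\frac{\d x}x\Big)\;,
$$
and Stirling's formula gives (\ref{Apm}) for $\|Y\|$ at any fixed point of the punctured disc, on any branch. The point $m$ is joined to this disc by a compact piece of a vertical trajectory in the face. This piece is progressive in both directions and $\Re z$ is constant on it. By Lemma \ref{LG} it changes $\log\|Y\|$ by $O(1)$.

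Let $\Lambda<0$. Then $z=z_+$ is a local coordinate at $\infty$, the function $z^2\psi$ is holomorphic, and $w\sim{\rm const}\cdot z^{1/2+\nu}$. The Frobenius series in $t=\lambda z$ shows that $\lambda^{1/2+\nu}w$ converges to a non-zero multiple of $\sqrt t\,I_\nu(t)$, which is not recessive. The limit of $\Phi_{out}$ found above gives $Y_+(m_+)=\lambda^{-1/2-\nu}e^{\lambda z_+(m_+)}(c\,\e_1+o(1))$ with $c\neq0$.

Let $\Lambda=0$. The path $c_+$ is progressive and $\psi=O(r^{-2})$ on it. At infinity $e^{-\lambda z_+}Y_+$ tends to a non-zero multiple of $\e_1$ independent of $\lambda$. The statement follows from Lemma \ref{LG}. \QED

\subsection{Global connection problem}

\begin{theorem}\label{thh}
For generic $\zeta$ the limit $h(\zeta)=\lim_{\lambda\to\infty}h_{\lambda,\lambda}(\zeta)$ exists. It is given by (\ref{hform}) for any choice of the paths in Lemma \ref{red}.
\end{theorem}
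{\it Proof.} The path $\gamma$ starts in the distinguished direction. By Lemma \ref{ends} and Proposition \ref{corner} the solution $y_-$ arrives at $m_+$ as $A_-e^{\lambda Z}(c\,\e_1+o(1))$, where $c\neq0$ and $\Re Z=\int_\gamma|\Re v|$. At $m_+$ the direction of $\gamma$ is opposite to the distinguished one. So, for the same branch of $v$, the solution $y_+$ is represented by $\pm iA_+(\e_2+o(1))$. Now (\ref{Wdet}) gives
$$
|W(\lambda\zeta,\lambda)|=2\lambda\,|A_-A_+|\,e^{\lambda\Re Z}\,(|c|+o(1))\;,
$$
and it remains to use (\ref{Apm}). \QED

Recall that a locally uniformly bounded above sequence of subharmonic functions on a connected surface either tends to $-\infty$ locally uniformly, or has a subsequence converging in $L^1_{loc}$ to a subharmonic function (\cite{Hor}, Th.4.1.9).

\begin{corollary}\label{cormu}
The functions $h_{\lambda,\lambda}$ converge in $L^1_{loc}(\Omega)$ to a subharmonic function equal to $h$ almost everywhere, and (\ref{mu}) holds.
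\end{corollary}
{\it Proof.} The upper bound is provided by Proposition \ref{upper}. By Proposition \ref{gener} and Theorem \ref{thh} the functions converge almost everywhere to the finite limit $h$. This excludes the first alternative and identifies all limit points. Finally, $\Delta h_{\lambda,\lambda}=2\pi\mu_\lambda$. \QED

We denote the subharmonic representative again by $h$.

\subsection{Example: the upper half-plane. Non-vanishing of $\mu$}

Let $\Lambda=0$ and $0<\arg\zeta<\pi$. The exterior itself is then a progressive path, since one can take $\Re\sqrt{V-\zeta^2}>0$. On this path $I<\infty$, because $\psi=O(r-r_-)$ at the horizon and $\psi=O(r^{-2})$ at infinity. Applying Lemma \ref{LG} from both ends we get
\begin{equation}
h=\Re(H+H_0)\;,\qquad H(\zeta)=\int_{-\infty}^{\infty}\big(\sqrt{V-\zeta^2}+i\zeta\big)\,\d r_*\;.
\label{upperh}
\end{equation}
Here $H_0$ is the sum of $-2a_-\log2a_-$ and a linear function of $\zeta$.

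\begin{proposition}\label{nonzero}
If $\Lambda=0$, the point $\zeta_0=(\max_{r>r_-}V)^{1/2}$ belongs to the support of $\mu$. If $\Lambda\neq0$ then $\mu\neq0$.
\end{proposition}
{\it Proof.} Let $\Lambda=0$. If $h$ were harmonic near $\zeta_0$, the function $H$ in (\ref{upperh}) would extend holomorphically to $\zeta_0$. But for real $\zeta>\zeta_0$ its boundary values satisfy
$$
H'(\zeta)=i\int\Big(1-\frac{\zeta}{\sqrt{\zeta^2-V}}\Big)\d r_*\;,
$$
and this is unbounded as $\zeta\downarrow\zeta_0$, since $\zeta_0^2-V$ has a multiple zero.

Let $\Lambda\neq0$. For $|\zeta|\geq1$, Proposition \ref{upper} with $T=\lambda|\zeta|$ gives
\begin{equation}
h(\zeta)\leq C|\zeta|-\sigma\,\Im\zeta\,\log|\zeta|\;.
\label{hgrowth}
\end{equation}
A harmonic function on $\C$ with such an upper bound is affine. Since $\sigma>0$, an affine function violates (\ref{hgrowth}) on the positive imaginary axis. \QED

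\section{Weyl law}

To sum (\ref{mu}) over $\ell$ we need to exclude frequencies with $|\omega|\ll\ell$. In the Schwarzschild case we also need to control a neighbourhood of the cut. Both regions contain non-generic $\zeta$, and we treat them by a direct argument.

\subsection{Progressive loops}

A compact piecewise smooth progressive path with $\Re Z>0$ can be slightly deformed, with fixed endpoints, so that $\Re z$ has a positive derivative. Indeed, if $z(\tau)$, $0\leq\tau\leq1$, runs from $0$ to $Z$, we replace $\Re z(\tau)$ by $(1-\epsilon)\Re z(\tau)+\epsilon\tau\Re Z$. The deformed path remains progressive for all nearby values of $\zeta$.

\begin{lemma}\label{loop}
Suppose that for $\zeta=\zeta_1$ there is a progressive loop with $\Re Z>0$, based at a point $b$ of the exterior, with the following properties. In the complement of the singularities of (\ref{rad}) it is homotopic to the loop which follows the exterior to a horizon $r_\pm$, encircles it once and returns. It starts with a branch $v$ and ends with $-v$. Then for large $\lambda$ the solution $y_\pm$ is non-zero and
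$$
\frac{y_\pm'(b)}{\lambda\,y_\pm(b)}=-\frac v{\d r}(b)+o(1)\;,
$$
uniformly for $\zeta$ near $\zeta_1$.
\end{lemma}
{\it Proof.} We apply Lemma \ref{LG} and return to the initial branch of $v$. Up to a scalar factor, the monodromy matrix equals $\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)+o(1)$. It is not scalar, so $y_\pm\not\equiv0$ by Remark \ref{conv}. All its eigenlines tend to $\C\e_2$, and $y_\pm$ is an eigenvector. \QED

\subsection{Low frequencies}

For $\Lambda=0$ we fix a closed sector $\theta_1\leq\arg\omega\leq\theta_2$ and consider only the points of this sector with $|\omega|\geq1$. The constants below may depend on the sector.

\begin{proposition}\label{low}
There exist $\epsilon,\lambda_*>0$ such that $W(\omega,\lambda)\neq0$ for $\lambda\geq\lambda_*$ and $|\omega|\leq\epsilon\lambda$.
\end{proposition}
{\it Proof.} We show that $\Re(y_-'/y_-)>0>\Re(y_+'/y_+)$ at $r_0$.

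For $\zeta=0$ we have $v=\pm\d r/(r\sqrt f)$. The primitive $z$ which vanishes at a horizon is real on the exterior, and $z^2$ is a local coordinate at the horizon. Go from $r_0$ towards the horizon, describe a small half-circle in the variable $z$, and return to $r_0$. This loop satisfies the assumptions of Lemma \ref{loop} with $\zeta_1=0$. This proves the inequality for $y_-$, and also for $y_+$ if $\Lambda>0$.

For $\Lambda<0$ take $\epsilon^2<\inf_{r\geq r_0}V$. Integration by parts in (\ref{rad}) gives
$$
\Re(py_+'\bar y_+)(r_0)=-\int_{r_0}^\infty p\Big(|y_+'|^2+\lambda^2\,\frac{V-\Re\zeta^2}{f^2}\,|y_+|^2\Big)\d r<0\;.
$$

For $\Lambda=0$ put $\theta=\pi/2-\arg\zeta$. Consider the path which follows the real axis from $r_0$ to $r_1$, then the spiral $r_1e^{(1+i\theta)\tau}$, $0\leq\tau\leq1$, and then the ray $\arg r=\theta$. On it
$$
v=\varrho\,\frac{\d r}r\;,\qquad\varrho=\frac{\sqrt{f-\zeta^2r^2}}f\;,
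$$
and $-\zeta^2r^2>0$ on the ray. Choose $r_1$ so large that $f$ is close to $1$ for $|r|\geq r_1$, and then choose $\epsilon$ small. The path is then progressive for all $|\zeta|\leq\epsilon$ in the sector.

On the ray $|\varrho|\asymp1+|\zeta r|$, and the first two derivatives of $\log\varrho$ and $\log P$ with respect to $\log r$ are uniformly bounded. Hence $\psi=O(|\varrho|^{-2})$ and $I=O(\log(1/|\zeta|))$. Since $|\zeta|\geq1/\lambda$, we have $I/\lambda\to0$. Lemma \ref{LG}, applied to the reversed path, gives $y_+'/(\lambda y_+)=-\varrho/r+o(1)$ at $r_0$. \QED

Denote by $n_\ell(R)$ the number of zeros of $W(\cdot,\lambda_\ell)$ with $|\omega|\leq R$, with the above restriction for $\Lambda=0$.

\begin{corollary}\label{nl}
For all $\ell$ and $R\geq1$ we have $n_\ell(R)\leq CR$. Moreover, $n_\ell(R)=0$ if $\lambda_\ell\geq\max(\lambda_*,R/\epsilon)$.
\end{corollary}
{\it Proof.} The second statement is Proposition \ref{low}. Put $A=\max(\lambda_*,1/\epsilon)$. Consider the functions $h_{T,\lambda}$ with $\lambda\leq AT$, where in addition $\lambda\geq1$ if $\Lambda\neq0$. By Proposition \ref{upper} and Lemma \ref{lower} they form a precompact set in $L^1_{loc}(\Omega)$. So their Laplacians have bounded mass on any compact set $K$, i.e. $W(\cdot,\lambda)$ has at most $C_KT$ zeros in $TK$.

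For $\Lambda\neq0$ and $\ell\geq1$ we take $T=R$. For $\Lambda\neq0$ and $\ell=0$ we use Proposition \ref{upper} and Jensen's formula, in which the term $\Im\zeta\log T$ has zero mean.

For $\Lambda=0$ we sum over the dyadic rings $T\leq|\omega|\leq2T$. We start from $T=1$ if $\lambda_\ell<\lambda_*$, and from $T=\max(1,\epsilon\lambda_\ell)$ otherwise. \QED

\subsection{The cut for the Schwarzschild black hole}

\begin{proposition}\label{cut}
Let $d=3$ and $\Lambda=q=0$. Every point of the rays $\arg\zeta=-\pi/2$ and $\arg\zeta=3\pi/2$ has a neighbourhood in which $W(\lambda\zeta,\lambda)\neq0$ for large $\lambda$. In particular, these rays have zero $\mu$-measure.
\end{proposition}
{\it Proof.} Since $\overline{W(\omega,\lambda)}=W(e^{\pi i}\bar\omega,\lambda)$, it suffices to consider $\zeta_1=\rho\,e^{-\pi i/2}$, $\rho>0$. Rescale $r$ so that $2M=1$. Then
$$
Q=G(r)\frac{(\d r)^2}{(r-1)^2}\;,\qquad G=1-\frac1r+\rho^2r^2\;.
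$$
The function $G$ has one real zero $x_0\in(0,1)$. It is negative on $(0,x_0)$ and positive on the rest of the real axis. In the half-disc $\{|r-1|<1,\ \Im r>0\}$ and on its open boundary arc we have $\Im G>0$. There we take $\sqrt G$ in the first quadrant and put
$$
v=\sqrt G\,\frac{\d r}{r-1}\;,\qquad\chi=\Re\int_{x_0}^rv\;,\qquad r-1=e^{\tau+i\phi}\;.
$$
Then $\chi_\tau=\Re\sqrt G>0$ and $\chi_\phi=-\Im\sqrt G<0$. Moreover, $\chi=0$ on $[0,x_0]$ and $\chi\to-\infty$ as $r\to1$. It follows that for small $\delta>0$ the level set $\chi=\delta$ is a graph $\tau=\tau(\phi)$. It is a vertical trajectory joining a point $b\in(1,2)$ to a point $b'$ of the arc $|r-1|=1$, and $b'\to0$ as $\delta\to0$.

Near $r=0$ the integral $z=\int_0^rv=2\sqrt{-r}\,(1+O(r))$ maps an upper half-neighbourhood of $0$ onto a quarter of a disc, and $\Re z=\chi$. The negative $r$-axis goes to the positive $z$-axis, and the positive $r$-axis goes to the imaginary one. Hence for small $\delta$ the point $b'$ is joined by a vertical segment to a point $b''<0$, and by a horizontal segment to a point of $(0,x_0)$.

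Consider the path which goes from $-\infty$ to $b''$ along the real axis and then vertically through $b'$ to $b$. It is progressive for the branch $-v$. It passes above both singular points $0$ and $1$, so it gives the continuation of $y_+$ prescribed for $\arg\omega=-\pi/2$. We deform a compact part of it as above. Its infinite part stays progressive for $\zeta$ near $\zeta_1$, since $\Re(1-1/r-\zeta^2r^2)>0$ there. By Lemma \ref{LG},
$$
\frac{y_+'(b)}{\lambda\,y_+(b)}=-\frac v{\d r}(b)+o(1)\;.
$$

Consider next the loop which goes vertically from $b$ to $b'$, horizontally to the interval $(0,x_0)$, and returns to $b$ along the complex conjugate path. It encircles $1$ and $x_0$, but not $0$. The continuation of $\chi$ through $(0,x_0)$ is odd under conjugation, so $\chi$ decreases along the loop from $\delta$ to $-\delta$. Thus the loop is progressive for the branch $-v$, and it returns with the opposite branch. By Lemma \ref{loop},
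$$
\frac{y_-'(b)}{\lambda\,y_-(b)}=+\frac v{\d r}(b)+o(1)\;.
$$
Both formulas are uniform near $\zeta_1$, and $v(b)\neq0$. Hence $W\neq0$. \QED

\subsection{Summation over angular momenta}

\begin{theorem}\label{main}
Let ${\mathcal S}\subset\Omega$ be an open sector of finite opening whose boundary rays have zero $\mu$-measure; for $\Lambda\neq0$ we also allow ${\mathcal S}=\C$. Let $N_{\mathcal S}(R)$ be the corresponding counting function, i.e. $N(R;\theta_1,\theta_2)$ or $N(R)$. Then
\begin{equation}
\lim_{R\to\infty}\frac{N_{\mathcal S}(R)}{R^d}=\frac2{d\,(d-2)!}\int_{\mathcal S}\frac{\d\mu(\zeta)}{|\zeta|^d}<\infty\;.
\label{final}
\end{equation}
\end{theorem}
{\it Proof.} Let $n_\ell(R)$ now count only those zeros which contribute to $N_{\mathcal S}(R)$. The term $\ell=0$ is $O(R)$. With $\ell=\lceil xR\rceil$ we therefore have
\begin{equation}
\frac{N_{\mathcal S}(R)}{R^d}=\int_0^\infty\frac{D_\ell}{R^{d-2}}\,\frac{n_\ell(R)}R\,\d x+o(1)\;.
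\label{sum}
\end{equation}
For fixed $x>0$ we have $\lambda_\ell/R\to x$ and $D_\ell/R^{d-2}\to2x^{d-2}/(d-2)!$. By Proposition \ref{low} the region $|\zeta|<\epsilon$ contributes neither to $n_\ell(R)$, for large $R$, nor to $\mu({\mathcal S})$. For all but countably many $x$ the circle $|\zeta|=1/x$ has zero $\mu$-measure. For such $x$ Corollary \ref{cormu} gives
$$
\frac{n_\ell(R)}R\;\longrightarrow\;x\,\mu\big({\mathcal S}\cap\{|\zeta|\leq1/x\}\big)\;.
$$
By Corollary \ref{nl} the integrand in (\ref{sum}) is uniformly bounded and supported in a fixed bounded interval. So the limit of (\ref{sum}) is finite and equals
$$
\frac2{(d-2)!}\int_0^\infty x^{d-1}\mu\big({\mathcal S}\cap\{|\zeta|\leq1/x\}\big)\,\d x\;.
$$
Changing the order of integration we get (\ref{final}). \QED

Only countably many rays have positive $\mu$-measure. Thus Theorem \ref{main} and Proposition \ref{nonzero} imply parts (a) and (b) of Theorem \ref{mainint}. Part (c) follows from Theorem \ref{main} and Proposition \ref{cut}.

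\section{Open problems}\label{open}

The following questions are not answered by the above results.
\begin{itemize}
\item For Kerr and Kerr--de Sitter black holes the frequencies with a given azimuthal number are the common zeros of a radial and an angular Wronskian, viewed as functions of $\omega$ and of the separation constant. The $L^1$ convergence used here does not by itself control the number of common zeros of two functions.
\item We have no estimate of the remainder in (\ref{final}). It would require asymptotics of $W$ which is uniform near non-generic $\zeta$.
\item The graph $\Sigma$ changes with $\zeta$, and we have not listed the regions where (\ref{hform}) is given by a single Abelian integral. For the Schwarzschild black hole we expect that in the cut plane $\mu$ is supported on two arcs issuing from $\pm\zeta_0$.
\item For $\Lambda=0$ and $d>3$, or $\Lambda=0$ and $q\neq0$, we do not know whether the cut carries a part of $\mu$. If it does, the count in the cut plane depends on subleading WKB terms.
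\end{itemize}

\appendix
\section{Reduction of paths on the graph $\Sigma$}\label{app}

Here we prove Lemma \ref{red}. Choose any access paths $c_\pm$. The complement of the poles and vertices retracts onto the graph $\Sigma$ in which each vertex is replaced by a small circle. Hence the exterior can be deformed to $c_-\gamma_0c_+^{-1}$, where $\gamma_0$ is a finite, possibly empty, chain of corners. We use two moves.
\begin{itemize}
\item If the chain reverses its direction at a midpoint, we merge the two adjacent corners into one. Their numbers $j$ add up.
\item We delete a non-admissible corner. By Lemma \ref{triv} either $j=0$, or $j$ is a multiple of $k+2$ and the monodromy around the vertex is trivial. So such a corner is a closed path with trivial monodromy.
\end{itemize}
Both moves preserve the continuation of solutions and decrease the number of corners. We may thus assume that $\gamma_0$ is reduced or empty.

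Let $\Lambda>0$. Replace $\gamma_0$ by $\alpha_-^n\gamma_0\alpha_+^{-n}$ and $c_\pm$ by $c_\pm\alpha_\pm^{-n}$. The three factors of the new chain admit no moves, so the moves occur only at their junctions. At a junction they stop as soon as a merge produces an admissible corner. The number of moves involving corners of $\gamma_0$ is bounded independently of $n$.

If $\gamma_0$ is used up, corners of $\alpha_-$ are merged with corners of $\alpha_+^{-1}$. Their numbers are $j,j'=\pm1$. The equality $j+j'=0$ would mean that both corners cross the same vertical ray. This is impossible, because the ray would then end both at $r_-$ and at $r_+$. Hence $j+j'=\pm2$, and by Lemma \ref{triv} the merged corner is admissible unless the vertex is two-valent. The loop $\alpha_-$ passes through a vertex which is not two-valent, since $\Sigma$ is connected and contains turning points. So the process stops within one period of $\alpha_-$.

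The total number of moves is therefore bounded independently of $n$. For large $n$ the first corner of $\alpha_-^n$ and the last corner of $\alpha_+^{-n}$ survive, and the resulting path $\gamma$ has the required properties.

For $\Lambda\leq0$ we apply the same argument to $\alpha_-^n\gamma_0$. We get a reduced path $\gamma$, as long as we wish, which starts in the direction of $\alpha_-$. If $\Lambda=0$, the point $m_+$ lies on an infinite edge, so $\gamma$ arrives at it from the vertex, as required.

If $\Lambda<0$, the condition at $m_+$ fails only when the last corner of $\gamma$ turns around $\infty$ and leaves along $c_+$. In this case we delete that corner and take its incoming half-edge, reversed, as the new $c_+$. This does not change the Wronskian, since $y_+$ is single-valued near $\infty$. \QED

\end{document}
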